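# Efficiency and bootstrap consistency of maximum likelihood in analytic semiparametric mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kiefer–Wolfowitz estimator maximizes a mixture likelihood jointly over a Euclidean parameter and an unrestricted mixing distribution. Its consistency has been known since 1956, but its efficiency has been proved only in models with special structure. We settle the efficiency question for bounded analytic kernels with a scalar latent variable whose true distribution satisfies Szegő's condition. Identifiability and nonsingular information imply that the estimator is asymptotically normal and efficient along a set of sample sizes of logarithmic density one. The exchangeably weighted bootstrap is consistent along the same set. The exceptional sample sizes cannot be removed: we construct a model in this class in which the estimator is not even root-$n$ consistent. Under a shift condition on the kernel there are no exceptions. This gives efficiency and bootstrap consistency in logistic regression with a nonparametric random intercept. None of the results requires a least favorable direction to exist.

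## 1. Introduction

Semiparametric mixtures describe unobserved heterogeneity without giving it a parametric form. The observations $X_1,\dots,X_n$ are i.i.d. with density
$$p_{\theta,G}(x)=\int k_\theta(x\mid z)\,dG(z),$$
where $\theta\in\mathbb R^d$ is of interest and the law $G$ of the latent variable is unknown. Kiefer and Wolfowitz [10] proved consistency of
$$(\hat\theta,\hat G)\in\arg\max_{\theta,G}\sum_{i=1}^n\log p_{\theta,G}(X_i).\tag{1}$$
The estimator needs no tuning and is a standard tool in biostatistics and econometrics [1, 6, 8].

Much less is known about the distribution of $\hat\theta$. The usual proof of efficiency needs a path through $(\hat\theta,\hat G)$ whose score is close to the efficient score. Two things stand in the way. The estimate $\hat G$ is typically discrete, so few two-sided paths pass through it. Also, the projection that defines the efficient score need only lie in the closure of the set of nuisance scores, so a least favorable direction may not exist even at the true parameter. Franssen, Nguyen and van der Vaart [7] describe the situation by saying that "efficiency of the maximum likelihood estimator is only known in special models." The efficient information can vanish in mixtures [9], so the question is whether $\hat\theta$ is efficient when the information is nonsingular.

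We answer this question for kernels that are analytic in $\theta$ and in a scalar $z$, with bounded likelihood ratios, when the true mixing distribution satisfies Szegő's condition. We also treat the bootstrap estimator
$$(\hat\theta^*,\hat G^*)\in\arg\max_{\theta,G}\sum_{i=1}^nW_{ni}\log p_{\theta,G}(X_i)\tag{2}$$
with exchangeable weights $W_{ni}$. There are three results.

1. In every identifiable model of this class with nonsingular information, $\hat\theta$ is efficient and the bootstrap is consistent along almost all sample sizes (Theorem 1).
2. The statement is false for all sample sizes. In one such model, $\sqrt n(\hat\theta-\theta_0)\to-\infty$ in probability along a subsequence (Theorem 2).
3. It is true for all sample sizes under a shift condition (Theorem 3). This covers the logistic mixed model of [1, 6], with no restriction on the fitted distribution and with, for example, normal true random effects.

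Our treatment of the bootstrap follows Cheng and Huang [4]. They linearize the weighted estimator about the true parameter, control the weighted empirical process by a multiplier inequality, project out the nuisance scores, and subtract the unweighted expansion. Their theorem assumes that a least favorable direction exists and that the estimator nearly solves the projected score equation. For mixtures, these assumptions are the unresolved part. We project instead onto a growing space of nuisance scores and show that the estimator nearly solves all the corresponding equations. The remaining nuisance directions are either invisible at the given sample size or belong to a thin transition zone, whose effect we bound. For Theorem 3 we also use the Blaschke product method of Fisher and Micchelli [5] from the theory of $n$-widths.

The closest earlier results are those of van der Vaart [18] and Murphy and van der Vaart [15]. They prove efficiency in examples, including paired exponential frailty and errors-in-variables models, where the efficient score has an explicit conditional form. Lindsay, Clogg and Grego [14] treat the Rasch model, and Lambert and Tierney [11] treat cell probabilities in Poisson mixtures. For binary responses with random effects, Butler and Louis [2] prove consistency, and Li, Zhang and Bing [12] give finite-sample guarantees for a sieve estimator. Zhang and Volgushev [20] obtain parametric rates in Gaussian and Poisson mixtures when the true mixing distribution is finitely supported.

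Section 2 gives the assumptions and Section 3 the main results. Section 4 constructs the required decompositions of the nuisance space. Section 5 treats two examples. Section 6 contains the main stochastic argument. Auxiliary lemmas and the counterexample are proved in the Appendix.

## 2. Background

Let $\Theta\subset\mathbb R^d$ be compact and convex, with $\theta_0$ in its interior. The latent variable takes values in $[-1,1]$, and $G$ ranges over all probability measures on this interval. A change of variable can bring an unbounded latent variable into this form; see Section 5.1.

Let $P$ be the law with density $p_0=p_{\theta_0,G_0}$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L_2(P)$, and $\Pi_V$ for the orthogonal projection onto $V$. The empirical measure is $\mathbb P_n$, and $\mathbb G_n=\sqrt n(\mathbb P_n-P)$. Constants $C$ may change from line to line and do not depend on $n$.

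**C1. Analyticity condition.** The density $p_0$ is positive. The maps $(\theta,z)\mapsto\kappa_{\theta,z}(x)=k_\theta(x\mid z)/p_0(x)$ extend holomorphically to a fixed complex neighborhood of $\Theta\times[-1,1]$, and are bounded there uniformly in $x$.

For a finite signed measure $\mu$, put $A_\theta\mu=\int\kappa_{\theta,z}\,d\mu(z)$ and $A=A_{\theta_0}$. A dot denotes the gradient in $\theta$. Let $\mathcal M$ be the set of signed measures with total mass zero and total variation at most 2, and let $\mathcal T$ be the closed linear span of $A\mathcal M$ in $L_2(P)$. The score, efficient score and efficient information are
$$\dot\ell=\dot A_{\theta_0}G_0,\qquad\tilde\ell=\dot\ell-\Pi_{\mathcal T}\dot\ell,\qquad\tilde I=P\tilde\ell\tilde\ell'.$$

**C2. Identifiability and information condition.** If $p_{\theta,G}=p_0$ almost surely, then $(\theta,G)=(\theta_0,G_0)$. The matrix $\tilde I$ is nonsingular.

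**C3. Szegő condition.** The density $g_0$ of the absolutely continuous part of $G_0$ satisfies
$$\int_{-1}^1\frac{\log g_0(z)}{\sqrt{1-z^2}}\,dz>-\infty.$$

Condition C3 asks for no smoothness and allows a singular part. It implies that $G_0$ has full support. By C1, the map $(\theta,G)\mapsto A_\theta G$ is continuous from the weak topology to the supremum norm, and so is its gradient. Hence the scores $A(bG_0)$, with $b$ bounded and $G_0b=0$, are dense in $\mathcal T$. Thus $\mathcal T$ is the usual nuisance tangent space.

We measure a set $\mathcal F\subset L_2(P)$ by its *size*
$$\lambda(\mathcal F)=\inf\bigl\{\|S\|_{\mathrm{HS}}:\ \mathcal F\subset\{Su:\|u\|_{\ell_2}\le1\}\bigr\},$$
where $S:\ell_2\to L_2(P)$ ranges over Hilbert–Schmidt operators. Clearly $\sup_{\mathcal F}\|f\|\le\lambda(\mathcal F)=\lambda([-1,1]\mathcal F)$, and $\lambda(T\mathcal F)\le\|T\|\lambda(\mathcal F)$ for a bounded operator $T$. A singleton $\{f\}$ has size $\|f\|$, and the unit ball of an $m$-dimensional subspace has size at most $\sqrt m$.

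Let $\mathcal Q$ be the convex hull, closed in the supremum norm, of the functions $a'\dot\kappa_{\theta,z}$ with $|a|\le1$, $\theta\in\Theta$ and $z\in[-1,1]$. Its members have mean zero, and
$$(A_\theta-A)\mu\in|\theta-\theta_0|\,\|\mu\|_{\mathrm{TV}}\,\mathcal Q.\tag{3}$$

**Lemma 1.**

(a) *For finite or countable Minkowski sums, $\lambda(\sum_l\mathcal F_l)\le\sum_l\lambda(\mathcal F_l)$.*

(b) *If $\lambda(\mathcal F)<\infty$, then $\lambda(\{f\in\mathcal F:\|f\|\le\varepsilon\})\to0$ as $\varepsilon\to0$.*

(c) *Under C1, $\mathcal Q\subset\{\sum_lc_l\varphi_l:|c_l|\le1\}$ for some functions with $\sum_l\|\varphi_l\|_\infty<\infty$. In particular, $\lambda(\mathcal Q)<\infty$.*

The proof is in Appendix A.1.

## 3. Main results: Efficiency and bootstrap consistency

The weights are those of Præstgaard and Wellner [16].

**W1.** The vector $(W_{n1},\dots,W_{nn})$ is exchangeable, nonnegative, independent of the data, and sums to $n$.

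**W2.** $\sup_n\int_0^\infty\sqrt{\Pr(W_{n1}>u)}\,du<\infty$.

**W3.** $\lim_{M\to\infty}\limsup_n\sup_{u\ge M}u^2\Pr(W_{n1}>u)=0$, and $n^{-1}\sum_i(W_{ni}-1)^2\to c^2>0$ in probability.

Efron's bootstrap and the Bayesian bootstrap satisfy these conditions with $c=1$. The constant weights $W_{ni}=1$ satisfy W1 and W2. Put $\mathbb P_n^*f=n^{-1}\sum_iW_{ni}f(X_i)$. Stochastic orders refer to the joint law of data and weights. The maxima in (1) and (2) exist by compactness, and any measurable maximizers may be used.

A set $\mathcal N\subset\mathbb N$ has *logarithmic density one* if $\sum_{n\le M,\,n\notin\mathcal N}1/n=o(\log M)$.

**Theorem 1.** *Assume C1–C3. There is a set $\mathcal N$ of logarithmic density one, depending only on the model and $(\theta_0,G_0)$, such that as $n\to\infty$ in $\mathcal N$,*
$$\sqrt n(\hat\theta-\theta_0)=\tilde I^{-1}\mathbb G_n\tilde\ell+o_P(1)\ \xrightarrow{d}\ N(0,\tilde I^{-1}).\tag{4}$$
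*For all weights satisfying W1–W3, along the same set,*
$$\sqrt n(\hat\theta^*-\hat\theta)=\tilde I^{-1}\sqrt n(\mathbb P_n^*-\mathbb P_n)\tilde\ell+o_P(1)\tag{5}$$
*and*
$$\sup_{x\in\mathbb R^d}\Bigl|\Pr\bigl(\tfrac{\sqrt n}{c}(\hat\theta^*-\hat\theta)\le x\mid X_1,\dots,X_n\bigr)-\Pr\bigl(\sqrt n(\hat\theta-\theta_0)\le x\bigr)\Bigr|=o_P(1).\tag{6}$$

In particular, if $\sqrt n(\hat\theta-\theta_0)$ has a limit law at all, it is the efficient normal law. The next theorem shows that there may be no limit law.

**Theorem 2.** *There are a model satisfying C1–C3, with $d=1$ and $G_0$ uniform, and a sequence $n_k\to\infty$ along which $\sqrt n(\hat\theta-\theta_0)\to-\infty$ in probability.*

To exclude this behavior, expand the kernel in Chebyshev polynomials $T_j$. By C1, for some $\rho<1$,
$$\kappa_{\theta_0,z}=\sum_{j\ge0}a_jT_j(z),\qquad\|a_j\|_\infty\le C\rho^j.\tag{7}$$

**C4. Shift condition.** There are $C<\infty$ and $\rho_1<1$ such that
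$$\Bigl\|\sum_{j\ge1}c_ja_{j+l}\Bigr\|\le C\rho_1^{\,l}\Bigl\|\sum_{j\ge1}c_ja_j\Bigr\|$$
for all $l\ge0$ and all finitely supported real sequences $(c_j)$.

**Theorem 3.** *Under C1–C4, the conclusions of Theorem 1 hold with $\mathcal N=\mathbb N$.*

By Lemma 23.3 of [19], (4) and (6) give valid confidence intervals.

**Corollary 1.** *Fix $a\ne0$, and let $\chi_\alpha^*$ be the conditional $\alpha$-quantile of $a'(\hat\theta^*-\hat\theta)/c$. Under the conditions of Theorem 1 or 3, the interval $[a'\hat\theta-\chi^*_{1-\alpha/2},\ a'\hat\theta-\chi^*_{\alpha/2}]$ covers $a'\theta_0$ with probability tending to $1-\alpha$ along $\mathcal N$.*

**Remark 1.** The theorems do not cover multivariate latent variables, or unbounded likelihood ratios such as those of Gaussian and Poisson kernels. Condition C3 excludes finite mixtures and any $G_0$ whose support is smaller than the latent space.

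Theorems 1 and 3 follow from one proposition. Suppose that for each large $n$ in an infinite set $\mathcal N$ we have numbers $m\ge1$ and $\gamma\in[n^{-1/2},1]$, and orthogonal finite-dimensional subspaces $V,U\subset\mathcal T$. All of these are nonrandom and may depend on $n$. Put
$$\Gamma=\mathrm{Id}-\Pi_V-\Pi_U,\qquad\mathcal C_n=\{f\in\sqrt nA\mathcal M:\|f\|\le1\}.$$

**P1.** $V$ has an orthonormal basis $e_j=A(b_jG_0)$, $1\le j\le K$, with $G_0b_j=0$ and $\|b_j\|_\infty\le\gamma\sqrt n\,j^{-5}$.

**P2.** $\lambda(\Gamma\mathcal C_n)\le\gamma$.

**P3.** $\dim U\le m$ and $m\gamma\to0$.

**P4.** $\sqrt m\,\sup_{q\in\mathcal Q}\|\Pi_Uq\|\to0$.

By P1, positivity of $G$ does not restrict perturbations of order $n^{-1/2}$ in the directions of $V$. By P2, $G$ can hardly move the density in directions orthogonal to $V\oplus U$. The space $U$ is the transition zone.

**Proposition 1.** *Under C1, C2, P1–P4, W1 and W2, as $n\to\infty$ in $\mathcal N$,*
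$$\sqrt n(\hat\theta^*-\theta_0)=\tilde I^{-1}\sqrt n(\mathbb P_n^*-P)\tilde\ell+o_P(1).$$

## 4. Verifications of conditions P1–P4

### 4.1. A representation of nuisance scores

In this section, analytic functions are defined on the open unit disc and have real Taylor coefficients. For $f=\sum_{j\ge0}f_j\zeta^j$, define
$$Lf=\sum_{j\ge0}f_ja_{j+1}.$$
By (7), the series converges uniformly, and $L$ is continuous under locally uniform convergence. We have $Lf\in\mathcal T$, because $a_j$ is the image under $A$ of $2T_j(z)\,dz/(\pi\sqrt{1-z^2})$ for $j\ge1$. For $\mu\in\mathcal M$,
$$A\mu=Lf_\mu,\qquad f_\mu(\zeta)=\sum_{j\ge0}\mu(T_{j+1})\zeta^j,\qquad|f_\mu(\zeta)|\le\frac2{1-|\zeta|}.\tag{8}$$

**Lemma 2.** *Under C1 and C3, there is an analytic $F$ with $e^{-C/(1-|\zeta|)}\le|F(\zeta)|\le1$ and the following property. For every bounded analytic $f$, there is a function $b$ with*
$$L(Ff)=A(bG_0),\qquad G_0b=0,\qquad\|b\|_\infty\le\|f\|_\infty.$$
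*Moreover, $bG_0\ne0$ if $f\ne0$.*

*Proof.* Put $g(\phi)=\pi g_0(\cos\phi)|\sin\phi|$ and $w=\min(g,1)/2$. By C3, $\log w$ is integrable. Let $F$ be the outer function
$$F(\zeta)=\exp\Bigl\{\frac1{2\pi}\int_{-\pi}^\pi\frac{e^{i\phi}+\zeta}{e^{i\phi}-\zeta}\log w(\phi)\,d\phi\Bigr\}.$$
Its coefficients are real because $w$ is even, and its boundary values have modulus $w$. The bounds on $|F|$ hold because the Poisson kernel lies between $0$ and $2/(1-|\zeta|)$.

Write $Ff=\sum_jh_j\zeta^j$. Let $\mu$ be the image under $\phi\mapsto\cos\phi$ of the measure
$$\frac2\pi\operatorname{Re}\{e^{i\phi}(Ff)(e^{i\phi})\}\,d\phi\quad\text{on }[0,\pi].$$
The real part has cosine series $\sum_jh_j\cos(j+1)\phi$. Hence $\mu$ has mass zero and $\mu(T_{j+1})=h_j$, so $A\mu=L(Ff)$. Finally, $|\mu|\le\|f\|_\infty\,g_0\,dz\le\|f\|_\infty G_0$. Take $b=d\mu/dG_0$. ∎

### 4.2. Almost all sample sizes

**Proposition 2.** *Under C1 and C3, conditions P1–P4 can be met along a set of logarithmic density one.*

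*Proof.* Let $h_l=L(F\zeta^{l-1})/l$ for $l\ge1$, so that $\|h_l\|\le C\rho^l$. Define $H:\ell_2\to\mathcal T$ by $Hu=\sum_lu_lh_l$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be its positive singular values and $\epsilon_i$ its left singular vectors.

Truncating the sum gives $\sigma_i\le C\rho^i$. So, with $t_i=\log(1/\sigma_i)$,
$$\#\{i:t_i\le t\}\le Ct\qquad(t\ge1).\tag{9}$$
Since $\sum_l|u_l|/l\le2\|u\|_{\ell_2}$, Lemma 2 shows that $\epsilon_i=A(bG_0)$ for some $b$ with $G_0b=0$ and $\|b\|_\infty\le2/\sigma_i$.

Put $t=\frac12\log n$ and $\gamma=e^{-\sqrt t/2}$. For a constant $C_1\ge1$ chosen below, let
$$V=\operatorname{span}\{\epsilon_i:t_i\le t-\sqrt t\},\qquad J_n=\{i:t-\sqrt t<t_i\le t+C_1\sqrt t\}.$$
Let $U=\operatorname{span}\{\epsilon_i:i\in J_n\}$ and $m=m_n=1\vee\#J_n$. By (9), both $K$ and $m$ are $O(t)$. This gives P3. It also gives P1 for large $n$, because $2e^{-\sqrt t}K^5\le\gamma$.

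For P2, take $\mu\in\mathcal M$ and write $f_\mu/F=\sum_{l\ge1}d_l\zeta^{l-1}$. Cauchy's estimate on $|\zeta|=1-1/(2\sqrt l)$, together with (8) and Lemma 2, gives $l|d_l|\le e^{C_2\sqrt l}$ uniformly in $\mu$. We have $A\mu=\sum_lld_lh_l$ and $\|\Gamma H\|\le e^{-t-C_1\sqrt t}$. Lemma 1(a) therefore gives
$$\lambda(\Gamma\mathcal C_n)\le e^t\sum_{l\ge1}e^{C_2\sqrt l}\min\{e^{-t-C_1\sqrt t},C\rho^l\}.$$
Choose $C_3$ such that $\sum_{l>C_3t}Ce^{C_2\sqrt l}\rho^l\le e^{-2t}$ for large $t$, and set $C_1=C_2\sqrt{C_3}+1$. The last display is then at most $C_3te^{-\sqrt t}+e^{-t}$, which is below $\gamma$ for large $n$.

Only P4 requires us to discard sample sizes. Let $\eta_i=\sup_{q\in\mathcal Q}\langle q,\epsilon_i\rangle^2$. By the definition of size, $\sum_i\eta_i\le\lambda(\mathcal Q)^2<\infty$. Also
$$\sup_{q\in\mathcal Q}\|\Pi_Uq\|^2\le\eta(n):=\sum_{i\in J_n}\eta_i.$$
Let $T=2^k$ and $\mathcal I_k=\{n:T\le\frac12\log n<2T\}$. For large $k$, an index $i$ can belong to $J_n$ for some $n\in\mathcal I_k$ only if $T/2\le t_i\le3T$. For each such $i$, the sum of $1/n$ over those $n$ is at most $C\sqrt T$. Put $\omega_k=\sum_{i:t_i\ge T/2}\eta_i$, which tends to zero. By (9),
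$$\sum_{n\in\mathcal I_k}\frac{m_n}n\le CT^{3/2},\qquad\sum_{n\in\mathcal I_k}\frac{\eta(n)}n\le CT^{1/2}\omega_k.$$
The Cauchy–Schwarz inequality yields
$$\sum_{n\in\mathcal I_k}\frac{\sqrt{m_n\eta(n)}}n\le CT\omega_k^{1/2}.$$
Keep in $\mathcal N$ those $n\in\mathcal I_k$ with $\sqrt{m_n\eta(n)}\le\omega_k^{1/4}$. Then P4 holds along $\mathcal N$. The sum of $1/n$ over the discarded $n\in\mathcal I_k$ is at most $C2^k\omega_k^{1/4}=o(2^k)$. Summing over $k$ shows that $\mathcal N$ has logarithmic density one. ∎

### 4.3. All sample sizes

We use the Carathéodory–Fejér theorem [3]. For each nonzero $x\in\mathbb C^{k+1}$, there is exactly one function $\sigma B$, with $\sigma>0$ and $B$ a Blaschke product of degree at most $k$, whose Taylor series begins with $x_0+\dots+x_k\zeta^k$. The number $\sigma$ is the least supremum norm of a holomorphic function on the disc with this beginning. Blaschke products here include a unimodular constant factor.

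**Proposition 3.** *Under C1–C4, conditions P1–P4 can be met with $\mathcal N=\mathbb N$.*

*Proof.* By truncation, C4 gives $\|L(\zeta^lf)\|\le C\rho_1^l\|Lf\|$ for every analytic $f$. Expanding $F$ and $1/F$ in power series, we obtain
$$C^{-1}\|Lf\|\le\|L(Ff)\|\le C\|Lf\|.\tag{10}$$
Let $\mathfrak B_k$ be the set of Blaschke products of degree at most $k$ with real coefficients. It is compact under locally uniform convergence. Define
$$\beta_k=\min_{B\in\mathfrak B_k}\|LB\|.$$
If $LB=0$, then (10) and Lemma 2 give $A(bG_0)=0$ with $|b|\le1$, $G_0b=0$ and $bG_0\ne0$. The distribution $(1+b)G_0$ then contradicts C2. Hence $\beta_k>0$. Multiplying $B$ by $\zeta^l$ gives
$$\beta_{k+l}\le C\rho_1^l\beta_k.\tag{11}$$

*Step 1: finding one more direction.* Let $\epsilon_1,\dots,\epsilon_k$ be orthonormal. For $x$ in the unit sphere of $\mathbb R^{k+1}$, let $\sigma_xB_x$ be the Carathéodory–Fejér function. Uniqueness gives $B_x\in\mathfrak B_k$ and $B_{-x}=-B_x$. Since $\max_j|x_j|\le\sigma_x\le\sum_j|x_j|$, uniqueness and compactness also show that $x\mapsto B_x$ is continuous.

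By the Borsuk–Ulam theorem, some $L(FB_x)$ is orthogonal to $\epsilon_1,\dots,\epsilon_k$. Its norm is at least $\beta_k/C$ by (10). After normalizing, Lemma 2 gives a unit vector orthogonal to $\epsilon_1,\dots,\epsilon_k$ of the form
$$\epsilon_{k+1}=A(bG_0),\qquad G_0b=0,\qquad\|b\|_\infty\le C/\beta_k.\tag{12}$$

*Step 2: approximating all mixtures.* We show that for each $k$ there is a subspace $V^+\subset\mathcal T$, of dimension at most $k$, such that
$$\lambda(\Gamma^+A\mathcal M)\le C\beta_k,\qquad\Gamma^+=\mathrm{Id}-\Pi_{V^+}.\tag{13}$$
Let $B$ attain $\beta_k$, and let $D=\prod_i(1-\bar\alpha_i\zeta)$, where the $\alpha_i$ are the zeros of $B$. Lift $\mu\in\mathcal M$ to the conjugation-invariant measure $\tilde\mu$ on the unit circle whose image under $\omega\mapsto\operatorname{Re}\omega$ is $\mu$. Then $f_\mu(\zeta)=\int(\omega-\zeta)^{-1}d\tilde\mu(\omega)$. Integrate the identity
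$$\frac1{\omega-\zeta}=\frac{B(\omega)-B(\zeta)}{B(\omega)(\omega-\zeta)}+\frac{B(\zeta)}{B(\omega)(\omega-\zeta)}$$
against $\tilde\mu$. This gives
$$f_\mu=\frac pD+B\sum_{j\ge0}c_j\zeta^j,\qquad c_j=\int\overline{\omega^{j+1}B(\omega)}\,d\tilde\mu(\omega),$$
where $p$ is a polynomial of degree less than $k$. By symmetry, the $c_j$ and $p$ are real, and $|c_j|\le2$. Take $V^+=\{L(p/D):\deg p<k\}$. Lemma 1(a) bounds the size in (13) by $2\sum_j\|L(\zeta^jB)\|\le C\beta_k$.

*Step 3: the space $V$.* Fix a large integer $r$. Constants below do not depend on $r$. The set $\Pi_{\mathcal T}\mathcal Q$ is totally bounded. We can therefore choose orthonormal scores $\epsilon_1,\dots,\epsilon_{k_0}$, each of the form $A(bG_0)$ with $b$ bounded and centered, whose span is within $1/r$ of every point of this set. Extend them to an infinite orthonormal sequence by Step 1.

Let $k_n$ be the least $k$ with $\beta_k\le n^{-1/2}$. Then $k_n\to\infty$ and $k_n=O(\log n)$. Put $K=k_n-r$ and $e_j=\epsilon_{K+1-j}$ for $1\le j\le K$, and let $V$ be their span. By (11),
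$$n^{-1/2}<\beta_{k_n-1}\le C\rho_1^{r+j-1}\beta_{K-j}.$$
So (12) gives $\|b_j\|_\infty\le C\sqrt n\rho_1^{r+j}$ for $j\le K-k_0$. The other $k_0$ functions $b_j$ do not depend on $n$, and $\sqrt nK^{-5}\to\infty$. Thus P1 holds for large $n$ with $\gamma=C\rho_1^r$.

*Step 4: the space $U$.* Take $V^+$ from Step 2 with $k=k_n+r$. Then $\lambda(\Gamma^+\sqrt nA\mathcal M)\le C\rho_1^r$. Since $e_j\in\|b_j\|_\infty A\mathcal M$, it follows that
$$\sum_j\|\Gamma^+e_j\|^2\le C\rho_1^{4r}<1$$
when $r$ is large. Hence $\Pi_{V^+}$ is injective on $V$. The space $U=V^+\cap V^\perp$ is the orthogonal complement of $\Pi_{V^+}V$ in $V^+$, so $\dim U\le2r$.

The operator $\Pi=\Pi_{V^+}-\Pi_U$ is a projection of rank $K$, and $\Pi e_j=\Pi_{V^+}e_j$. Therefore
$$\|\Gamma-\Gamma^+\|_{\mathrm{HS}}^2=\|\Pi-\Pi_V\|_{\mathrm{HS}}^2=2K-2\sum_j\|\Pi e_j\|^2=2\sum_j\|\Gamma^+e_j\|^2.$$
Because $\mathcal C_n$ lies in the unit ball,
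$$\lambda(\Gamma\mathcal C_n)\le\lambda(\Gamma^+\mathcal C_n)+\|\Gamma-\Gamma^+\|_{\mathrm{HS}}\le C\rho_1^r.$$
Finally, $\sup_{\mathcal Q}\|\Pi_Uq\|\le1/r$, since $U\subset\mathcal T$ is orthogonal to $\epsilon_1,\dots,\epsilon_{k_0}$.

For each large $r$, these bounds hold for all large $n$, with $m=2r$ and $\gamma=C\rho_1^r$. Letting $r=r_n\to\infty$ slowly enough gives P1–P4. ∎

## 5. Examples

In both examples $X=(Y,\xi)$, where $Y\in\{0,1\}^M$ with $M\ge2$, and the covariates $\xi=(\xi_1,\dots,\xi_M)$ lie in a compact subset of $\mathbb R^{dM}$. A random intercept $\alpha$ is independent of $\xi$. Given $(\xi,\alpha)$, the responses are independent and
$$\Pr(Y_t=1\mid\xi,\alpha)=\Lambda(\alpha+\theta'\xi_t).$$
The law of $\xi$ is absorbed in the dominating measure. Write $\eta_t=\theta_0'\xi_t$ and $H_G(\eta)=\int\Lambda(\alpha+\eta)\,dG$.

### 5.1. Logistic regression with a random intercept

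Let $\Lambda(u)=e^u/(1+e^u)$. The likelihood is maximized over all laws of $\alpha$ on $[-\infty,\infty]$.

**Corollary 2.** *Assume the following.*

(i) *The variable $\eta_1$ has infinite support.*

(ii) *There are no $a\ne0$ and measurable $\psi$ with $a'\xi_1=\dots=a'\xi_M=\psi(\eta_1)$ almost surely.*

(iii) *The true law of $\alpha$ has a density $f_0$ with $\int\log f_0(\alpha)/\cosh(\alpha/2)\,d\alpha>-\infty$.*

*Then $\tilde I$ is nonsingular and the conclusions of Theorem 1 hold with $\mathcal N=\mathbb N$.*

Condition (ii) allows covariates that are constant within clusters, whose coefficients cannot be estimated by conditional likelihood. Condition (iii) holds for normal, logistic and Student distributions and for their finite mixtures.

*Proof.* Put $z=\tanh(\alpha/2)$. Then (iii) becomes C3, and
$$k_\theta(y,\xi\mid z)=\prod_{t=1}^M\frac{\{(1+z)e^{\theta'\xi_t}\}^{y_t}(1-z)^{1-y_t}}{1-z+(1+z)e^{\theta'\xi_t}}.$$
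The denominators and $p_0$ are bounded away from zero by compactness. This gives C1.

*Identifiability.* Suppose that $p_{\theta,G}=p_0$, and put $a=\theta-\theta_0$. Comparing outcomes with $\sum_ty_t=1$ gives $a'\xi_1=\dots=a'\xi_M$. Such outcomes have positive probability, so $G$ charges $\mathbb R$ and $H_G$ is strictly increasing. The equation $H_G(\theta'\xi_1)=H_{G_0}(\eta_1)$ then makes $a'\xi_1$ a function of $\eta_1$. Hence $a=0$.

By (i) and analyticity, $H_G=H_{G_0}$ on $\mathbb R$. The limits at $\pm\infty$ identify the masses at infinity. The rest of $G$ is identified because the logistic characteristic function has no zeros.

*Information.* Let $s=\sum_ty_t$. Every $f\in\mathcal T$ is a function of $(s,\xi)$, and $E(fY_1\mid\xi)$ is a function of $\eta_1$. Both properties hold on $A\mathcal M$ and are preserved by $L_2$ limits. On the other hand, $a'\dot\ell$ equals $\sum_ty_ta'\xi_t$ minus a function of $(s,\xi)$, and
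$$E(a'\dot\ell\,Y_1\mid\xi)=a'\xi_1H_{G_0}'(\eta_1),\qquad H_{G_0}'>0.\tag{14}$$
So $a'\dot\ell\in\mathcal T$ forces $a=0$ by (ii). This proves C2.

*Shift condition.* Fix $\xi$ and put
$$u_t=-\tanh(\eta_t/4),\qquad Q(z)=\prod_t(1-2u_tz+u_t^2),\qquad\chi(\zeta)=\prod_t(\zeta-u_t).$$
The function $z\mapsto\kappa_{\theta_0,z}(y,\xi)$ is a positive multiple of $(1+z)^s(1-z)^{M-s}/Q(z)$. As $y$ varies, these functions span the space $\mathcal R=\{p/Q:\deg p\le M\}$, which has dimension $M+1$.

For a polynomial $f$ and $\psi\in\mathcal R$, define
$$[f,\psi]=\frac1\pi\int_0^{2\pi}e^{i\phi}f(e^{i\phi})\psi(\cos\phi)\,d\phi.$$
Then $Lf(y,\xi)=[f,\kappa_{\theta_0,\cdot}(y,\xi)]$. With $z=(\zeta+\zeta^{-1})/2$, the function
$$\chi(\zeta)\frac{p(z)}{Q(z)}=\frac{\zeta^Mp(z)}{\prod_t(1-u_t\zeta)}$$
is holomorphic on the closed disc. So $[f,\psi]$ depends only on the remainder of $f$ modulo $\chi$.

If $[f,\psi]=0$ for all $f$, then $\psi$ is constant. Hence the pairing has rank $M$, and no nonzero remainder annihilates $\mathcal R$. It follows that $\{E((Lf)^2\mid\xi)\}^{1/2}$ is a norm on the $M$-dimensional space of remainders. It is continuous in $\xi$, so it is equivalent to the Euclidean norm of the coefficients, uniformly in $\xi$.

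Multiplication by $\zeta$ acts on remainders through the companion matrix of $\chi$, whose eigenvalues are the $u_t$. Choose $\rho_1$ with $\sup_{\xi,t}|u_t|<\rho_1<1$. The resolvents of these matrices are uniformly bounded on the circle of radius $\rho_1$. By Cauchy's formula, their $l$th powers have norm at most $C\rho_1^l$. Thus
$$E\{(L(\zeta^lf))^2\mid\xi\}\le C\rho_1^{2l}E\{(Lf)^2\mid\xi\}.$$
Taking expectations gives C4, and Theorem 3 applies. ∎

### 5.2. Probit regression with a random intercept

Let $\Lambda=\Phi$, and let $\alpha$ range over a compact interval, identified affinely with $[-1,1]$. This model has no conditional likelihood of the logistic kind. Condition C1 holds because $\Phi$ is entire. Assume C3, $\theta_0\ne0$, and that the law of $(\xi_1,\xi_2)$ dominates a positive multiple of Lebesgue measure on some ball. We verify C2, so that Theorem 1 applies.

Put
$$J_G(\eta_1,\eta_2)=\int\Phi(\alpha+\eta_1)\Phi(\alpha+\eta_2)\,dG,\qquad\mathcal D=(\partial_1-\partial_2+\eta_1-\eta_2)\partial_1\partial_2.$$
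Direct differentiation gives, for $v>0$,
$$\mathcal D[J_G(v\eta)]=(1-v^2)(\eta_1-\eta_2)\,\partial_1\partial_2[J_G(v\eta)],\tag{15}$$
and the last factor is positive.

If $p_{\theta,G}=p_0$, differentiating $\Pr(Y_1=1\mid\xi)$ in $\xi_1$ gives $\theta=v\theta_0$ with $v>0$. Then $J_G(v\eta)=J_{G_0}(\eta)$ on an open set, and (15) gives $v=1$. Analytic continuation and deconvolution of $H_G$ give $G=G_0$.

If $a'\dot\ell\in\mathcal T$, then (14) makes $a'\xi_1$ a function of $\eta_1$, so $a$ is a multiple of $\theta_0$. For $f\in\mathcal T$, the function $E(fY_1Y_2\mid\xi)$ is an $L_2$ limit of linear combinations of the $J_G$. It is therefore annihilated by $\mathcal D$, in the sense of distributions, on an open set. For $f=\theta_0'\dot\ell$, this function is $\partial_vJ_{G_0}(v\eta)|_{v=1}$, which is not annihilated by $\mathcal D$, by (15). Hence $a=0$.

## 6. Proofs of Proposition 1 and Theorems 1 and 3

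Assume W1 and W2, and let $n\to\infty$ in $\mathcal N$. In the proof of Proposition 1 we omit the stars, and write $\mathbb P=\mathbb P_n^*$ and $\mathbb Z=\sqrt n(\mathbb P-P)$.

Let $\mathcal L$ be the algebra generated by the functions $\kappa_{\theta,z}$ and their first derivatives, closed in the supremum norm. It is separable. Suprema over its subsets can therefore be taken over countable subsets, and choices of versions in $L_2(P)$ cause no difficulty. The following lemma is proved in Appendix A.2.

**Lemma 3.** *For $f\in L_2(P)$, $E(\mathbb Zf)^2\le C\|f\|^2$. For $\mathcal F\subset\mathcal L$,*
$$E\sup_{\mathcal F}|\mathbb Zf|\le C\lambda(\mathcal F),\qquad E\sup_{\mathcal F}\mathbb Pf^2\le\lambda(\mathcal F)^2,\qquad E\sup_{\mathcal F}|\mathbb Z(f^2)|\le C\lambda(\mathcal F)\sup_{\mathcal F}\|f\|_\infty.$$

### 6.1. Proof of Proposition 1

*Step 1: consistency.* Put $r_{\theta,G}=A_\theta G-1$ and $\hat r=r_{\hat\theta,\hat G}$. By concavity,
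$$\mathbb P\log(1+\hat r/2)\ge\tfrac12\mathbb P\log(1+\hat r)\ge0.$$
The functions $\log(1+r_{\theta,G}/2)$ form a compact set in the supremum norm. So $\mathbb P-P$ tends to zero in probability uniformly on them. By Jensen's inequality and C2, the continuous function $P\log(1+r_{\theta,G}/2)$ is negative except at $(\theta_0,G_0)$. Hence $(\hat\theta,\hat G)\to(\theta_0,G_0)$ in probability, and $\|\hat r\|_\infty=o_P(1)$.

*Step 2: a reference mixture.* Put $Z_j=\mathbb Ze_j$ and
$$\bar u=\sum_jZ_je_j,\qquad\bar b=n^{-1/2}\sum_jZ_jb_j,\qquad\bar G=(1+\bar b)G_0,\qquad\bar r=A\bar G-1=\bar u/\sqrt n.$$
By Lemma 3, $\max_j|Z_j|/j=O_P(1)$. Thus $\|\bar b\|_\infty=O_P(\gamma)$, and $\bar u$ is an $O_P(1)$ multiple of a member of
$$\mathcal V=\Bigl\{\sum_jc_je_j:|c_j|\le j\Bigr\}.$$
Note that $\|A(bG_0)\|_\infty\le\|b\|_\infty$ for every $b$. From now on we work on the event that $\|\bar b\|_\infty\le1/4$, $\|\hat r\|_\infty\le1/4$ and $\hat\theta$ is interior. Its probability tends to one, and on it $\bar G$ is a probability measure with $G_0\le2\bar G$.

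Let $\tau=\sqrt n(\hat\theta-\theta_0)$ and $s=\sqrt n(\hat r-\bar r)$. Then
$$s=v+\tau'q_1,\qquad v=\sqrt nA(\hat G-\bar G),\qquad q_1=\int_0^1\dot A_{\theta_0+t(\hat\theta-\theta_0)}\hat G\,dt.\tag{16}$$
By Step 1, $\|q_1-\dot\ell\|_\infty=o_P(1)$. Since $v\in\mathcal T$, we get $P\tilde\ell s=(\tilde I+o_P(1))\tau$. So there is a constant $C_0\ge1$ such that, with probability tending to one,
$$|\tau|\le C_0\|s\|,\qquad\|v\|\le C_0\|s\|.\tag{17}$$
We restrict to this event as well.

Let $V_1$ and $U_1$ be the unit balls of $V$ and $U$. Let $\mathcal Y$ consist of the members of $\mathcal L$ that, as elements of $L_2(P)$, lie in
$$U_1+C_0\Gamma\mathcal C_n+C_0\Gamma\mathcal Q.$$
Then $\lambda(\mathcal Y)\le C\sqrt m$. With $\delta=1\vee\|s\|$, (16) and (17) give
$$\Pi_Vs\in\delta V_1,\qquad s-\Pi_Vs\in\delta\mathcal Y.\tag{18}$$

*Step 3: the score at the reference mixture.* Put $\mathcal B=\mathcal V+\mathcal Q$ and $\mathcal F=V_1+\mathcal Q+\mathcal Y$. All their members have mean zero. By P1,
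$$\sum_jj\|e_j\|_\infty\le C\gamma\sqrt n,\qquad\sum_{i,j}ij\|e_ie_j\|\le2\sum_jj^3\|e_j\|_\infty\le C\gamma\sqrt n.$$
Multiplication by a bounded function $\varphi$ multiplies sizes by at most $\|\varphi\|_\infty$. Using Lemma 1(a), Lemma 1(c) and $\gamma\sqrt n\ge1$, we obtain, for the classes of pointwise products,
$$\sup_{\mathcal B}\|h\|_\infty\le C\gamma\sqrt n,\qquad\lambda(\mathcal B\cdot\mathcal B)\le C\gamma\sqrt n,\qquad\lambda(\mathcal B\cdot\mathcal F)\le C\gamma\sqrt{nm}.\tag{19}$$
Lemma 3 now gives
$$\sup_{h\in\mathcal B,\,f\in\mathcal F}|(\mathbb P-P)hf|=O_P(\gamma\sqrt m),\qquad\mathbb P\bar u^4=O_P(\gamma^2n).\tag{20}$$
We also have $\sup_{\mathcal F}\mathbb Pf^2=O_P(m)$, by (20) for $V_1$ and by Lemma 3 for $\mathcal Q+\mathcal Y$. By the Cauchy–Schwarz inequality,
$$\sup_{\mathcal F}n^{-1/2}\mathbb P|f|\bar u^2=O_P(\gamma\sqrt m).\tag{21}$$

Define the linear functionals
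$$\bar R(f)=\sqrt n\,\mathbb P\frac f{1+\bar r},\qquad R(f)=\sqrt n\,\mathbb P\frac f{1+\hat r}.$$
For $f$ of mean zero,
$$\bar R(f)=\mathbb Zf-\mathbb Pf\bar u+n^{-1/2}\mathbb P\frac{f\bar u^2}{1+\bar r},$$
and $Pf\bar u=\mathbb Z\Pi_Vf$. By (20) and (21), uniformly over $\mathcal F$,
$$\bar R(f)=\mathbb Z(f-\Pi_Vf)+O_P(\gamma\sqrt m)=O_P(\sqrt m).\tag{22}$$
The last bound uses $\lambda((\mathrm{Id}-\Pi_V)\mathcal F)\le C\sqrt m$.

*Step 4: distance to the reference mixture.* We have $\log(1+t)\le t-t^2/6$ for $|t|\le2/3$. Apply this with $t=s/\{\sqrt n(1+\bar r)\}$. The likelihood at $(\hat\theta,\hat G)$ is at least that at $(\theta_0,\bar G)$. Together with (18), this gives
$$\mathbb Ps^2\le10\bar R(s)\le10\,\delta\sup_{\mathcal F}|\bar R|.\tag{23}$$

Fix $M\ge1$ and suppose that $\|s\|>M\sqrt m$, so that $\delta=\|s\|$. Write $s/\delta=h+y$ with $h\in V_1$ and $y\in\mathcal Y$. Since $\|s\|_\infty\le\sqrt n/2$ and $\gamma\sqrt m\to0$, (19) gives, for large $n$,
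$$\|y\|_\infty\le\frac{\sqrt n}{M\sqrt m}.$$
By Lemma 3, the supremum of $|(\mathbb P-P)y^2|$ over all $y\in\mathcal Y$ obeying this bound has expectation at most $C/M$. By (20), $(\mathbb P-P)(h^2+2hy)=o_P(1)$ uniformly.

Hence, outside an event of probability $C/M+o(1)$, the inequality $\|s\|>M\sqrt m$ implies $\mathbb Ps^2\ge\delta^2/2$. By (23), it then implies $\delta\le20\sup_{\mathcal F}|\bar R|$. Since $M$ is arbitrary, (17), (22) and (23) give
$$\|s\|+|\tau|=O_P(\sqrt m),\qquad\mathbb Ps^2+|\bar R(s)|=O_P(m).\tag{24}$$
These bounds involve the dimension of $U$ but not that of $V$.

*Step 5: the score at the estimator.* We have the identity
$$R(f)-\bar R(f)=-\mathbb P\frac{fs}{(1+\hat r)(1+\bar r)}.\tag{25}$$
The reciprocal of the denominator differs from 1 by at most $C(|s|+|\bar u|)/\sqrt n$. For $h\in V_1\cup\mathcal Q$, the bounds (19), (21) and (24) therefore give
$$|R(h)-\bar R(h)+\mathbb Phs|\le Cn^{-1/2}\mathbb P|h|(s^2+\bar u^2)=O_P(\gamma m).$$
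By (18), (20) and (24), $\mathbb Phs=\langle h,s\rangle+O_P(\gamma m)$. Combining this with (22) and P3, we get, uniformly over $V_1\cup\mathcal Q$,
$$R(h)=\mathbb Z(h-\Pi_Vh)-\langle h,s\rangle+o_P(1).\tag{26}$$
In particular, $\sup_{\mathcal Q}|R|=O_P(\sqrt m)$.

*Step 6: the nuisance score equations nearly hold on $V$.* Moving $\hat G$ toward a point mass cannot increase the likelihood. This gives the gradient inequality of Lindsay [13]:
$$D(z):=1-\mathbb P\frac{\kappa_{\hat\theta,z}}{1+\hat r}\ge0,\qquad\int D\,d\hat G=0.$$
We integrate it against measures comparable to $G_0$. A related device, perturbing the truth rather than the estimator, was used for the Grenander estimator by Söhl [17].

For $\mu$ of mass zero, $\sqrt n\int D\,d\mu=-R(A_{\hat\theta}\mu)$. By (25), $R(s)\le\bar R(s)$. Hence (3) and (24) give
$$n\int D\,d\bar G=R(s)-R\{\sqrt n(A_{\hat\theta}-A)\bar G\}\le\bar R(s)+|\tau|\sup_{\mathcal Q}|R|=O_P(m).$$
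Since $D\ge0$ and $G_0\le2\bar G$, it follows that $n\int|D|\,dG_0=O_P(m)$.

By P1, each $h\in V_1$ equals $A(bG_0)$ with $G_0b=0$ and $\|b\|_\infty\le2\gamma\sqrt n$. Write $h=A_{\hat\theta}(bG_0)-(A_{\hat\theta}-A)(bG_0)$ and use (3). Then
$$|R(h)|\le2\gamma n\int|D|\,dG_0+2\gamma|\tau|\sup_{\mathcal Q}|R|=O_P(\gamma m).$$
Comparing with (26) and taking the supremum over $V_1$, we conclude that
$$\|\Pi_Vs\|=o_P(1).\tag{27}$$

*Step 7: the equation for $\theta$.* Let $q_2=\dot A_{\hat\theta}\hat G$. Its coordinates lie in $\mathcal Q$, and $\|q_2-\dot\ell\|_\infty=o_P(1)$. Since $\hat\theta$ is interior, $R(q_2)=0$. By (16) and (26),
$$\mathbb Z(q_2-\Pi_Vq_2)=\langle q_2,\Pi_Vs\rangle+\langle\Pi_Uq_2,s\rangle+\langle q_2,\Gamma v\rangle+P\{q_2(\Gamma q_1)'\}\tau+o_P(1).\tag{28}$$
The first term on the right is $o_P(1)$ by (27). The second is $o_P(1)$ by P4 and (24). The third is $O_P(\gamma\sqrt m)$ by P2, because $v\in C_0\delta\,\mathcal C_n$.

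A fixed $f$ in the linear span of $A\mathcal M$ with $\|f\|\le1$ belongs to $\mathcal C_n$ for large $n$. By P2 and density, $\Gamma f\to0$ for every $f\in\mathcal T$. Thus $\Gamma\dot\ell\to\tilde\ell$ in $L_2(P)$, and the matrix multiplying $\tau$ in (28) is $\tilde I+o_P(1)$.

By P4, we also have $\dot\ell-\Pi_V\dot\ell\to\tilde\ell$. Lemma 1(b), applied to $2\mathcal Q$, and Lemma 3 give $\mathbb Z(\mathrm{Id}-\Pi_V)(q_2-\dot\ell)=o_P(1)$. So the left side of (28) is $\mathbb Z\tilde\ell+o_P(1)$. We have shown that
$$\mathbb Z\tilde\ell=(\tilde I+o_P(1))\tau+o_P(1).$$
Since $\mathbb Z\tilde\ell=O_P(1)$, the proposition follows. ∎

### 6.2. Proofs of Theorems 1 and 3

Take $\mathcal N$ from Proposition 2 or 3. Proposition 1 with constant weights gives (4). Subtracting (4) from Proposition 1 with bootstrap weights gives (5).

By Markov's inequality, the remainder in (5) tends to zero in conditional probability, in probability. The exchangeable bootstrap central limit theorem [16, Theorem 2.2] states that, under W1–W3, the conditional law of $\sqrt n(\mathbb P_n^*-\mathbb P_n)f$ converges weakly in probability to $N(0,c^2\operatorname{Var}f)$ for every square-integrable vector $f$. Apply it with $f=\tilde I^{-1}\tilde\ell$. The limit has a continuous distribution function, so (6) follows from (4). ∎

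## Appendix

### A.1. Proof of Lemma 1

(a) Suppose that $S_l$ covers $\mathcal F_l$ as in the definition of size, with $\|S_l\|_{\mathrm{HS}}=\lambda_l>0$ and $\Lambda=\sum_l\lambda_l<\infty$. On the direct sum of the domains, put $S(u_1,u_2,\dots)=\sum_l(\Lambda/\lambda_l)^{1/2}S_lu_l$. This operator covers $\sum_l\mathcal F_l$, and $\|S\|_{\mathrm{HS}}=\Lambda$.

(b) Suppose that $S$ covers $\mathcal F$, and let $\Pi$ project onto its first $p$ left singular vectors. By (a), the size in question is at most $\varepsilon\sqrt p+\|(\mathrm{Id}-\Pi)S\|_{\mathrm{HS}}$. Let $\varepsilon\to0$ and then $p\to\infty$.

(c) Cover $\Theta\times[-1,1]$ by finitely many polydiscs of radius $\varepsilon$, centered in this set, whose threefold enlargements lie in the neighborhood of C1. At each center, expand the coordinates of $\dot\kappa$ in Taylor series. By Cauchy's estimates, the coefficient with multi-index $\nu$, multiplied by $\varepsilon^{|\nu|}$, has supremum norm at most $C2^{-|\nu|}$. Let the $\varphi_l$ be these scaled coefficients. The set $\{\sum_lc_l\varphi_l:|c_l|\le1\}$ is convex, is compact in the supremum norm, and contains the generators of $\mathcal Q$. ∎

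### A.2. Proof of Lemma 3

By W1, $\mathbb Zf=n^{-1/2}\sum_iW_{ni}\{f(X_i)-Pf\}$. Write $W_{ni}=\int_0^\infty1\{W_{ni}>u\}\,du$. Minkowski's inequality and W2 give $EW_{n1}^2\le C$, which proves the first claim.

Let $N_u=\#\{i:W_{ni}>u\}$. Conditioning on the weights and using $E\sqrt{N_u}\le\sqrt{n\Pr(W_{n1}>u)}$, we get
$$E\sup_{\mathcal F}|\mathbb Zf|\le\int_0^\infty E\sqrt{N_u/n}\,du\cdot\max_{k\le n}E\sup_{\mathcal F}|\mathbb G_kf|\le C\max_{k\le n}E\sup_{\mathcal F}|\mathbb G_kf|.\tag{29}$$
This is a form of the multiplier inequality used in [4, 16].

We may take $\mathcal F$ countable. Suppose that $S$ covers $\mathcal F$, and let $f_l$ be the images under $S$ of the coordinate vectors. Off a single null set, each $f\in\mathcal F$ equals $\sum_lc_lf_l$ with $\sum_lc_l^2\le1$. Hence
$$f^2\le\sum_lf_l^2,\qquad(\mathbb G_kf)^2\le\sum_l(\mathbb G_kf_l)^2.$$
With (29), these give the first two displayed bounds of the lemma. The same argument bounds the expected supremum of the Rademacher process on $\mathcal F$ by $\|S\|_{\mathrm{HS}}$. Symmetrization and the contraction principle then give
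$$E\sup_{\mathcal F}|\mathbb G_k(f^2)|\le8\|S\|_{\mathrm{HS}}\sup_{\mathcal F}\|f\|_\infty.$$
Applying (29) to the class of squares completes the proof. ∎

### A.3. Proof of Theorem 2

*The model.* Let $X=(J,Y)\in\{0,1,2,\dots\}\times\{-1,1\}$, $\Theta=[-1/4,1/4]$ and $\theta_0=0$. Let $G_0$ be uniform, and put
$$k_\theta(j,y\mid z)=\tfrac12w_j\bigl\{1+y(\theta+\varphi_j(z))\bigr\}.$$
Here the $w_j$ are positive probabilities, $w_0=1/2$ and $\varphi_0=0$. For $j\ge1$, $\varphi_j$ will be a real polynomial of exact degree $j$, with $G_0\varphi_j=0$ and $|\varphi_j|\le1/4$ on the complex disc $|z|\le3$.

Every such model satisfies C1 and C3. Cell $0$ identifies $\theta$, and the other cells then identify all moments of $G$. Since $\dot\ell=y$ and $y1\{j=0\}\perp\mathcal T$, we have $\tilde I\ge1/2$. So C2 holds as well.

*The construction.* Put $d_0=0$ and $n_0=4$. Before stage $k\ge1$, the cells $j\le d_{k-1}$ have been defined and have total probability $1-2^{-k}$. Fix an integer $m$ with
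$$\sqrt{2^{-k-2}m/(2\pi)}\ge2k,$$
and fix distinct points $z_1,\dots,z_m\in[-1,1]$. For a large integer $N$, put $n=\lceil N^{1/2}36^N\rceil$ and $d_k=2(N+m)$. For $i\le m$, let
$$j_i=2(N+i),\qquad\psi_i(z)=\{1-(z-z_i)^2/4\}^{N+i},$$
$$\varphi_{j_i}=6^{-N}(\psi_i-G_0\psi_i),\qquad w_{j_i}=2^{-k-2}/m.$$
The other cells in $(d_{k-1},d_k]$ share probability $2^{-k-2}$ equally. They receive any centered polynomials of the right degrees that are bounded by $1/n$ on the disc.

On the disc, $|\varphi_{j_i}|\le2\cdot5^m(5/6)^N$. So for large $N$ we have $n>n_{k-1}$, and all polynomials of stage $k$ are bounded by $1/n_{k-1}$. On $[-1,1]$, we have $0\le\psi_i(z)\le e^{-N(z-z_i)^2/4}$. Hence, as $N\to\infty$,
$$\inf_{[-1,1]}\sqrt n\varphi_{j_i}\ge-o(1),\qquad\sqrt nG_0|\varphi_{j_i}|=o(1),\qquad\sqrt n\varphi_{j_i}(z_l)=N^{1/4}\bigl(1\{i=l\}+o(1)\bigr).\tag{30}$$

A *completion* is any admissible choice of the cells $j>d_k$ with $|\varphi_j|\le1/n$. We claim that, at sample size $n$,
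$$\limsup_{N\to\infty}\ \sup\ \Pr(\sqrt n\hat\theta\ge-k)\le k^{-2},\tag{31}$$
where the supremum is over completions and choices of maximizer. Given the claim, fix $N$ so large that the supremum is at most $2k^{-2}$, and put $n_k=n$. The final model is a completion of every stage, so the theorem follows.

*Proof of (31).* Let $N\to\infty$ along any sequence of completions. Call the cells $1\le j\le d_{k-1}$ *old* and the cells $j_i$ *new*. Each of these cells forms a group. All other cells, including cell 0, form one further group $*$. The number of groups and their probabilities $w_g$ do not depend on $N$. The variables
$$S_g=n^{-1/2}\sum_lY_l1\{J_l\in g\}$$
converge jointly to independent $N(0,w_g)$ variables.

Put $\hat\mu_j=\hat\theta+\hat G\varphi_j$ and $\hat\mu_*=\hat\theta$. For cells in group $*$, $|\hat\mu_j-\hat\mu_*|\le1/n$. If $n_g$ is the number of observations in group $g$, comparison with the true likelihood gives
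$$0\le\sum_l\log(1+Y_l\hat\mu_{J_l})\le2+\sum_g\bigl(S_g\sqrt n\hat\mu_g-n_g\hat\mu_g^2/6\bigr).$$
Thus $\sqrt n\hat\mu_g=O_P(1)$ for every group. Define
$$R_j=n^{-1/2}\sum_l\frac{Y_l1\{J_l=j\}}{1+Y_l\hat\mu_j},$$
and let $R_*$ be the sum of the $R_j$ over group $*$. Expanding the denominator gives
$$R_g=S_g-w_g\sqrt n\hat\mu_g+o_P(1)=O_P(1).\tag{32}$$

The gradient inequality says that $\sum_jR_j\{\varphi_j(z)-\hat G\varphi_j\}\le0$ for all $z\in[-1,1]$. After multiplication by $\sqrt n$, the cells of group $*$ contribute at most 4 in absolute value. For the other cells, $\sqrt n\hat G\varphi_j=O_P(1)$. Therefore
$$\Psi(z):=\sqrt n\sum_{j\text{ old or new}}R_j\varphi_j(z)$$
is bounded above by $O_P(1)$, uniformly in $z$. Since $G_0\Psi=0$, we have $G_0|\Psi|=O_P(1)$.

By (30), the new cells contribute $o_P(1)$ to this norm. The old polynomials are fixed and linearly independent. Hence $\sqrt nR_j=O_P(1)$ for every old cell. Evaluating $\Psi$ at $z_i$ and using (30) now gives $R_{j_i}\le o_P(1)$.

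On the event $\sqrt n\hat\theta\ge-k$, (30) and (32) also give $R_{j_i}\le S_{j_i}+kw_{j_i}+o_P(1)$. Writing $S^-=\max(-S,0)$, we obtain on this event
$$R_{j_i}\le-S_{j_i}^-+kw_{j_i}+o_P(1),\qquad R_*\le S_*+kw_*+o_P(1).$$
With probability tending to one, $\hat\theta$ is interior, and so $\sum_gR_g=0$. Up to an event of vanishing probability, $\sqrt n\hat\theta\ge-k$ therefore implies
$$\sum_{i=1}^mS_{j_i}^--S_*\le k+o_P(1).$$
The left side converges in law to a variable with mean $\sqrt{2^{-k-2}m/(2\pi)}\ge2k$ and variance at most 1. Chebyshev's inequality proves (31). ∎
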